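\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\wt}{wt}

\title{Fukaya-Seidel categories\\ of the mirrors of Grassmannians}
\author{Claude}
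\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The potential function of the Gelfand-Cetlin system on $\Gr(k,n)$ extends to a regular function on an affine variety, the Marsh-Rietsch mirror. We prove that the derived Fukaya-Seidel category of this function is equivalent to the derived category of coherent sheaves on $\Gr(k,n)$ for all $k$ and $n$.
\end{abstract}

\section{Introduction}

Let $X=\Gr(k,n)$ be the Grassmannian of $k$-planes in $\bC^n$, and put $N=k(n-k)$. Nishinou, Nohara, and Ueda \cite{NNU} counted holomorphic disks bounded by torus fibers of the Gelfand-Cetlin system on $X$. With the Novikov parameter set to one, the answer is the Laurent polynomial
\begin{equation}\label{eq:EHX}
 y_{11}+\sum_{i<k,\ j}\frac{y_{i+1,j}}{y_{ij}}
 +\sum_{i,\ j<n-k}\frac{y_{i,j+1}}{y_{ij}}+\frac{1}{y_{k,n-k}}
\end{equation}
of Eguchi, Hori, and Xiong \cite{EHX} on the torus $\bT=(\bC^*)^N$.

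This function can have too few critical points to be a mirror of $X$. Two are missing for $\Gr(2,4)$, and Nohara and Ueda \cite{NU} showed that their place in the Fukaya category is taken by a non-torus fiber with two bounding cochains. On the mirror side, the missing points lie in a partial compactification of $\bT$ due to Rietsch \cite{Rie} and Marsh and Rietsch \cite{MR}. Take a second copy of $\Gr(k,n)$ with Pl\"ucker coordinates $p_I$. For $r\in\bZ/n\bZ$, set
\[
 J_r=\{r+1,\dots,r+k\},\qquad J_r^+=\{r+1,\dots,r+k-1,\,r+k+1\}.
\]
The \emph{Marsh-Rietsch mirror} of $X$ is the pair
\begin{equation}\label{eq:MR}
 Y=\{p_{J_r}\neq0\text{ for all }r\},\qquad
 W=\sum_{r\in\bZ/n\bZ}\frac{p_{J_r^+}}{p_{J_r}}\colon Y\longrightarrow\bC .
\end{equation}

Kontsevich's homological mirror symmetry conjecture for $X$ has two halves:
\begin{itemize}
\item The Fukaya category of $X$ is equivalent to the category of matrix factorizations of $W$.
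\item The derived category $D^b\coh X$ is equivalent to the derived Fukaya-Seidel category $D^b\Fuk W$, which is generated by Lefschetz thimbles.
\end{itemize}
The first half is the subject of \cite{NU,Cas}. The second half is known for toric manifolds, and for del Pezzo and other rational surfaces; see \cite{Sei01,AKO,Abo09,FLTZ,HK} among others. For Grassmannians, the known evidence includes the computation of the Jacobi ring and the Gauss-Manin system of $W$ \cite{Rie,MR}, and the description of Stokes matrices by exceptional collections \cite{Ued,GGI}. To our knowledge, the equivalence itself has not been proved for any Grassmannian other than a projective space.

We prove the second half for all Grassmannians. Assume $2\le k\le n-2$ from now on. The totally positive part of $Y$ is a Lefschetz thimble $L_0$, and rotating it gives thimbles $L_j$ for $j\in\bZ$. Our results are as follows.

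\begin{theorem}\label{th:main1}
There is an equivalence
\[
 D^b\coh\Gr(k,n)\cong D^b\Fuk W
\]
of $\bC$-linear triangulated categories which sends $\cO(j)$ to $L_j$ for every $j\in\bZ$.
\end{theorem}

\begin{theorem}\label{th:main2}
Let $\Delta$ be the Gelfand-Cetlin polytope of $(X,\cO(1))$, and let $i\le j$.
\begin{enumerate}
\item The Floer cohomology $\Hom^*(L_i,L_j)$ is concentrated in degree zero, and has a basis indexed by the lattice points of $(j-i)\Delta$.
\item There are isomorphisms $\Hom(L_i,L_j)\cong H^0(X,\cO(j-i))$ under which the Floer product is the multiplication of sections.
\end{enumerate}
\end{theorem}

In particular, every distinguished basis of thimbles gives a full exceptional collection on $X$. For the example of \cite{NU}, one obtains the following.

\begin{corollary}\label{cr:24}
For $\Gr(2,4)$, the thimbles of the two critical points in $Y\setminus\bT$ along a suitable path correspond, up to shifts, to the tautological subbundle and the dual of the tautological quotient bundle.
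\end{corollary}

The proof does not describe a basis of thimbles. We move the $L_j$ to linear Lagrangians in $\bT$. Holomorphic triangles which stay in $\bT$ give the coordinate ring of the toric degeneration of $X$, and the other triangles deform it. The cyclic symmetry of $(Y,W)$, which does not preserve $\bT$, forces the deformed relations to be the Pl\"ucker relations. This embeds $D^b\coh X$ in $D^b\Fuk W$. The image is preserved by the Serre functor, and a count of critical points shows that it is everything.

We use two results from symplectic topology without proof: Seidel's Picard-Lefschetz theory, and Abouzaid's theorem on Lagrangian sections in the mirror of a toric variety. The closest earlier works are \cite{Abo06}, from which we take the linear Lagrangians, and \cite{Pas}, which computes a coordinate ring on a partially compactified mirror of $\mathbb P^2$. Filtering Floer products by intersections with a divisor is an idea of Seidel \cite{Sei02}. Positive real loci are used as mirrors of structure sheaves in \cite{Pom}, and the last step of our proof is a variant of automatic generation \cite{PS,Pom}. The relation between the tropicalization of $W$ and toric degenerations of $X$ is developed in \cite{RW}.

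\section{The mirror of the Grassmannian}

\subsection{The Gelfand-Cetlin chart}

For $0\le i\le k$ and $0\le j\le n-k$, let $p_{i\times j}$ be the Pl\"ucker coordinate with index
\[
 \{1,\dots,k-i\}\cup\{k-i+j+1,\dots,k+j\}.
\]
It equals $p_{J_0}$ if $ij=0$. If $ij\ne0$, and $i=k$ or $j=n-k$, then it equals $p_{J_r}$ with $r=k+j-i$.

\begin{proposition}[Marsh and Rietsch \cite{MR}]\label{pr:chart}
The open subset $\bT\subset Y$ where no $p_{i\times j}$ vanishes is an algebraic torus with coordinates
\[
 y_{ij}=p_{i\times j}/p_{(i-1)\times(j-1)},\qquad 1\le i\le k,\quad 1\le j\le n-k,
\]
and $W|_\bT$ is given by \eqref{eq:EHX}. The form $\bigwedge d\log y_{ij}$ extends to a holomorphic volume form $\Omega$ on $Y$ with simple poles along the divisors $p_{J_r}=0$.
\end{proposition}

The variety $Y$ has commuting automorphisms
\[
 \sigma\colon p_I\mapsto p_{I+1},\qquad
 \zeta\colon p_I\mapsto \exp\Bigl(\frac{2\pi\ii}{n}\sum_{a\in I}a\Bigr)p_I ,
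\]
which preserve $\Omega$ up to constants and satisfy $W\circ\sigma=W$ and $W\circ\zeta=e^{2\pi\ii/n}W$.

Put $M=H_1(\bT;\bZ)=\bZ^N$, and write $y=\exp(u+\ii\theta)$ with $u\in M_\bR$ and $\theta\in M_\bR/2\pi M$. Then $\zeta$ translates $\theta$ by $2\pi w/n$, where $w\in M$ has entries $w_{ij}=i+j-1$. We write \eqref{eq:EHX} as $\sum_{\alpha}y^\alpha$. Each exponent satisfies $\langle\alpha,w\rangle\equiv1\bmod n$.

\subsection{The Gelfand-Cetlin polytope}

The Gelfand-Cetlin polytope is
\[
 \Delta=\{x\in M_\bR\mid 0\le x_{11},\ \ x_{ij}\le x_{i+1,j},\ \ x_{ij}\le x_{i,j+1},\ \ x_{k,n-k}\le1\}.
\]
We also use the polytope
\[
 P=w-n\Delta=\{u\in M_\bR\mid\langle\alpha,u\rangle\le1\text{ for all }\alpha\}.
\]

The winding number of $p_{i\times j}/p_{J_0}$ along $x\in M$ is
\[
 \nu_{ij}(x)=x_{ij}+x_{i-1,j-1}+x_{i-2,j-2}+\cdots,
\]
and the $\nu_{ij}$ form a basis of the dual lattice. We write $x\prec x'$ if $x\ne x'$ and $\nu_{ij}(x)\le\nu_{ij}(x')$ for all $(i,j)$, with equality whenever $i=k$ or $j=n-k$. The \emph{weight} $\wt(x)\in\bZ^n$ is the list of winding numbers of $p_{J_r}/p_{J_{r-1}}$ for $r=1,\dots,n$. Thus the sum of its first $r$ entries is the sum of the entries of $x$ on the diagonal $j-i=r-k$. Note that $x\prec x'$ implies $\wt(x)=\wt(x')$.

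The lattice points of $\Delta$ are the non-decreasing arrays of zeros and ones. They are labeled as $x_I$ by the $k$-element subsets $I\subset\{1,\dots,n\}$ through
\[
 \wt(x_I)=\mathbf 1_I-\mathbf 1_{I_0},\qquad I_0=\{n-k+1,\dots,n\},
\]
where $\mathbf 1_I$ is the indicator vector. In particular $x_{I_0}=0$. Taking level sets shows that a lattice point of $d\Delta$ is, in a unique way, a sum of $d$ lattice points of $\Delta$ which form a chain for the entrywise order. We abbreviate $S\cup\{a,b\}$ to $Sab$ when $a,b\notin S$.

\begin{lemma}\label{lm:lattice}
The lattice points of $2\Delta$ have the following properties.
\begin{enumerate}
\item If $|S|=k-1$, then $x_{Sa}+x_{Sb}$ is the only one of its weight.
\item If $|S|=k-2$ and $a<b<c<d$, then
\[
 x_{Sab}+x_{Scd}\quad\text{and}\quad x_{Sac}+x_{Sbd}=x_{Sad}+x_{Sbc}
\]
are distinct, and are the only ones of their weight.
\item None of them is $\succ x_I$, for any $I$.
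\end{enumerate}
\end{lemma}

\begin{proof}
The entrywise order on the $x_I$ is the pointwise order on the functions $r\mapsto|I\cap[1,r]|$. The weight of a chain $x_I\le x_J$ determines $\mathbf 1_I+\mathbf 1_J$, which gives 1. In 2, the pairs $\{Sab,Scd\}$ and $\{Sac,Sbd\}$ are chains, whereas $Sad$ and $Sbc$ are incomparable, with join $Sac$ and meet $Sbd$. For 3, consider one diagonal at a time. A sequence $(0,\dots,0,1,\dots,1)$ maximizes every partial sum among non-decreasing sequences of non-negative integers of the same length and sum.
\end{proof}

\section{Critical points of the potential function}

We equip $Y$ with the K\"ahler form $\omega=dd^c\Psi$, where
\[
 \Psi=\Bigl(\sum_I|p_I|^2\Bigr)^n\Big/\prod_r|p_{J_r}|^2 .
\]
This is the restriction of the Euclidean form under the closed embedding of $Y$ in an affine space by anticanonical sections. It is invariant under $\sigma$ and $\zeta$. The squared length of a tangent vector $\xi$ is comparable to
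\begin{equation}\label{eq:metric}
 \Psi\cdot\bigl(|\xi|_{\mathrm{FS}}^2+|\partial\log\Psi(\xi)|^2\bigr),
\end{equation}
where FS stands for the Fubini-Study metric.

Identify both $\bC^n$ and its dual with the space of sequences satisfying $v(a+n)=(-1)^{k-1}v(a)$, and let $C$ be the shift $(Cv)(a)=v(a+1)$.

\begin{lemma}\label{lm:vector}
There is a holomorphic bundle map $T^*\Gr(k,n)\to T\Gr(k,n)$ with the following property. If $V\in Y$, and $\xi$ is the image of $v\otimes g\in V\otimes V^\perp=T_V^*\Gr(k,n)$, then
\[
 dW(\xi)=g(Cv),\qquad |\partial\log\Psi(\xi)|\le\mathrm{const}\cdot|v|\,|g| .
\]
\end{lemma}

\begin{proof}
For $z\in V$, define $s_z\colon\bZ\to\bC$ by $s_z(1)=0$ and $s_z(a+1)-s_z(a)=g(a)z(a)$. It is $n$-periodic because $g(z)=0$. Let $\xi$ be the tangent vector represented by the linear map $V\to\bC^n$ given by $(\xi z)(a)=v(a)s_z(a)$. For $a>r$ one has
\[
 (\xi z)(a)=s_z(r+1)\,v(a)+v(a)\sum_{r<b<a}g(b)z(b).
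\]
The first term is an endomorphism of $V$ with trace $s_v(r+1)$, and the second term is strictly triangular. Hence the minors of a basis of $V$ vary by
\[
 \dot p_{J_r}=s_v(r+1)\,p_{J_r},\qquad
 \dot p_{J_r^+}=s_v(r+1)\,p_{J_r^+}+g(r+k)\,v(r+k+1)\,p_{J_r}.
\]
Both assertions follow by summing over $r$.
\end{proof}

\begin{proposition}\label{pr:tame}
\begin{enumerate}
\item The function $W$ has at most $\binom nk$ critical points, and all of them are non-degenerate.
\item The function $\Psi^{1/2}|dW|$ has a positive lower bound outside a compact set. Symplectic parallel transport exists along every path of regular values.
\end{enumerate}
\end{proposition}

\begin{proof}
The transpose of the map in Lemma \ref{lm:vector} sends $dW$ to the vector field generated by $C$. Since $C$ has distinct eigenvalues, this vector field has $\binom nk$ zeros, all non-degenerate. This proves 1.

The zeros are the subspaces spanned by geometric progressions. They lie in $Y$, since their coordinates $p_{J_r}$ are non-zero multiples of a Vandermonde determinant. For $V$ outside a compact subset of $Y$, we can therefore choose unit vectors $v$ and $g$ with $|g(Cv)|$ bounded below. By \eqref{eq:metric}, the corresponding $\xi$ has length $O(\Psi^{1/2})$, which gives the lower bound. The horizontal lift of a unit vector then has length $O(\Psi^{1/2})$. Using \eqref{eq:metric} again, the proper function $\log\Psi$ has bounded derivative along it.
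\end{proof}

In fact all the zeros are critical points \cite{MR,Kar}. The estimate in 2 is Malgrange's condition, which allows one to treat $W$ as an exact Lefschetz fibration. Some critical points share a critical value. Their thimbles along a common path are disjoint, and can be listed in any order.

Let $Y_{>0}=\{\theta=0\}\subset\bT$. It is Lagrangian, since $\Psi$ is invariant under complex conjugation. The restriction of $W$ to it is a proper, strictly convex function of $u$. Hence $Y_{>0}$ is the thimble over a ray $[W_+,\infty)$. Its critical point is the totally positive one, and no critical value has modulus greater than $W_+$ \cite{Kar,Cas}.

For $j\in\bZ$, consider a path of increasing modulus which leaves $e^{2\pi\ii j/n}W_+$ radially, turns around the origin through the angle $-2\pi j/n$, and then follows the positive real axis. We define $L_j$ as the thimble over this path which initially coincides with $\zeta^jY_{>0}$. We grade it with respect to $\Omega$ so that its phase vanishes on the initial part. Each $L_j$ is invariant under $\sigma$.

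\section{Floer cohomologies of Lefschetz thimbles}

We begin with the facts on Fukaya-Seidel categories that we need, for which we refer to \cite[Sections 18 and 19]{Sei08}, \cite{Sei12}, and \cite{GPS}. Call a contractible Lagrangian $L\subset Y$ \emph{admissible} if $W|_L$ is proper and maps the complement of a compact set into a ray with argument in $(-\pi,\pi)$. A graded admissible Lagrangian which is isotopic to a thimble through admissible Lagrangians defines an object of $D^b\Fuk W$, and isotopic ones define isomorphic objects. Moreover:
\begin{itemize}
\item For a sequence of objects whose rays have strictly decreasing arguments, the morphisms from earlier to later objects, and the operations $\fm_d$ among them, are computed by intersection points and holomorphic polygons.
\item A distinguished basis of thimbles is a full exceptional collection, and Hurwitz moves act by mutations.
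\end{itemize}
Moving a thimble past all the other members of a basis turns its end once around the origin. Thus the Serre functor $\mathbb S$ satisfies
\begin{equation}\label{eq:Serre}
 \mathbb S L_j\cong L_{j-n}\quad\text{up to a shift.}
\end{equation}
By Moser's argument, changing the K\"ahler potential on a compact set affects neither the category nor the isomorphism classes of thimbles.

\subsection{Lagrangian sections in the torus}

In this subsection, $\bT$ carries the flat K\"ahler form $\sum du_{ij}\wedge d\theta_{ij}$. Fix arbitrary integers $j_0,\dots,j_m$ and small numbers $0<\varepsilon_0<\dots<\varepsilon_m$, and put $\tau_s=j_s/n+\varepsilon_s$. For $s<t$, $d=j_t-j_s$, and $x\in M$, set
\[
 q_x=\frac{dw/n-x}{\tau_t-\tau_s}.
\]
Since $\langle\alpha,dw/n-x\rangle\in d/n+\bZ$, the points $q_x$ form a discrete set disjoint from $\partial P$, and
\begin{equation}\label{eq:inside}
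 q_x\in P\iff
 \begin{cases}x\in d\Delta&\text{if }d\ge0,\\ x\in\Int(d\Delta)&\text{if }d<0.\end{cases}
\end{equation}

Choose $\eta>0$ much smaller than the distance from these points to $\partial P$. Let $B$ be a smooth convex body which contains $P$ in its interior and lies in the $\eta$-neighborhood of $P$. Let $\delta$ be the distance from $B$, and put $B'=\{\delta\le\eta\}$. Take a smooth function $\chi$ on $[0,\infty)$ which vanishes near $0$ and satisfies $0\le\chi'(r)\le r$, with $\chi'(r)=r$ for $r\ge\eta$. Define
\[
 H=\tfrac12|u|^2-\chi(\delta(u)),\qquad f=\nabla H .
\]
The map $f$ is the identity on $B$, is the nearest-point projection to $B$ outside $B'$, and sends $M_\bR\setminus P$ into the $2\eta$-neighborhood of $\partial P$. For a large number $\ell$, consider the Lagrangian sections
\[
 \Gamma_s=\bigl\{\theta=2\pi\bigl(j_sw/n-\tau_sf(u/\ell)\bigr)\bigr\}\subset\bT .
\]
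The sections $\Gamma_s$ and $\Gamma_t$ meet transversally, in one point $e_x$ over $u=\ell q_x$ for each $x$ as in \eqref{eq:inside}. This point has degree $0$ if $d\ge0$, and degree $N$ if $d<0$.

Let $(X_0,\cO(1))$ be the polarized toric variety of $\Delta$, which is the toric degeneration of $X$ in \cite{GL,BCKS}.

\begin{theorem}[Abouzaid \cite{Abo06,Abo09}; see also \cite{Han,FLTZ}]\label{th:toric}
The directed $A_\infty$-category of $\Gamma_0,\dots,\Gamma_m$ in $\bT$ is quasi-isomorphic to the directed subcategory of $\perf X_0$ on $\cO(j_0),\dots,\cO(j_m)$. The point $e_x$ corresponds to a class on which the torus acts by the character $x$.
\end{theorem}

We add two comments on conventions. The cited results concern smooth projective toric varieties. We apply them to a projective crepant resolution of $X_0$, for which the pull-back functor on $\perf X_0$ is fully faithful. Also, the version for complete sections in \cite{Han} uses a different smoothing of the support function of $P$ in place of $H$. For either function and large $u$, the gradient at $u$ lies near $P$ and nearly maximizes $\langle u,\cdot\rangle$ there. It therefore stays near $\partial P$ under linear interpolation. The interpolating sections have bounded geometry and remain uniformly apart at infinity. The monotonicity lemma \cite{Sik} and the usual continuation argument then show that the category is independent of this choice, and of the choice of a uniformly tame almost complex structure.

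We now straighten the sections over an annulus in the base of $W$.

\begin{lemma}\label{lm:straight}
If $\eta$ is small and $\ell$ is large, then there is a Lagrangian section $\Gamma_s'$ with the following properties.
\begin{enumerate}
\item It is $O(1/\ell)$-close to $\Gamma_s$ in $C^1$, and differs from $\Gamma_s$ only within a bounded distance of $\partial(\ell P)$.
\item The set of its points over $\ell B'$ with $\log|W|\le\ell+1$ is a closed ball $D_s$, and $\arg W=2\pi(j_s/n-\tau_s)$ on the part of $D_s$ where $\log|W|\ge\ell$.
\end{enumerate}
The construction works, and depends smoothly on $\tau$, when $\tau_s$ is replaced with any $\tau$ between $0$ and $\tau_s$. It changes nothing when $\tau=0$.
\end{lemma}

\begin{proof}
The function $\rho_0(u)=\log W(e^u)$ is convex, differs from $\max_\alpha\langle\alpha,u\rangle$ by a bounded amount, and has gradient bounded below outside a compact set. Put $c=1-2\pi\ii\tau/\ell$ and $m_\alpha=e^{\langle\alpha,u\rangle-\rho_0}$. On the part of the section over $\ell B$, we have
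\begin{equation}\label{eq:W}
 W=e^{2\pi\ii j_s/n}\,e^{c\rho_0}\sum_\alpha m_\alpha^{\,c}.
\end{equation}
Here $\sum m_\alpha=1$, the functions $m_\alpha\log m_\alpha$ are bounded, and so are the derivatives of $\log m_\alpha$. Hence the last sum is $1+O(1/\ell)$, together with its derivatives. Over $\ell(B'\setminus B)$, the arguments of the monomials differ from those in \eqref{eq:W} by $O(\eta)$, so that $|W|\ge e^{\rho_0}/2>e^{\ell+2}$ there.

Put $\rho=\log|W|$ and $\vartheta=2\pi(j_s/n-\tau)$. On the collar $\ell-1\le\rho\le\ell+2$ of the section, \eqref{eq:W} gives
\[
 \rho=\rho_0+O(1/\ell),\qquad \arg W=\vartheta+O(1/\ell),
\]
again with derivatives. On a neighborhood of the collar whose width is independent of $\ell$, the derivatives of $\log W$ are bounded and $|d\log W|$ is bounded below. The Hamiltonian vector field of $\rho$ is therefore uniformly transverse to the hypersurface $\arg W=\vartheta$. Let $h$ be its flow time from this hypersurface. Then $h=O(1/\ell)$ along the collar, with derivatives, so the Hamiltonian vector field of $h$ is tangent to the collar up to $O(1/\ell)$.

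The Poisson bracket of $\rho$ and $h$ is constant. Their flows thus give symplectic product coordinates $F\times\bR_\rho\times\bR_h$ near the collar, where $F$ is a fiber of $W$. In these coordinates the collar is a Lagrangian suspension
\[
 (z,\rho)\longmapsto(\iota_\rho(z),\ \rho,\ h_\rho(z)),\qquad z\in S^{N-1},
\]
in which $\partial_\rho\iota_\rho$ and $h_\rho$ are $O(1/\ell)$. Replace it with
\[
 (z,\rho)\longmapsto\bigl(\iota_{\beta(\rho)}(z),\ \rho,\ \beta'(\rho)h_{\beta(\rho)}(z)\bigr),
\]
where $\beta$ is a self-map of $[\ell-1,\ell+2]$, of a shape independent of $\ell$, which is constant near $[\ell,\ell+1]$ and is the identity near the ends. The result is Lagrangian and $O(1/\ell)$-close to the collar in $C^1$, so it is again a section. It lies in $\{h=0\}=\{\arg W=\vartheta\}$ when $\ell\le\rho\le\ell+1$.
\end{proof}

The sections $\Gamma_s'$ have the same intersection points as the $\Gamma_s$. They differ from the $\Gamma_s$ by compactly supported Hamiltonian isotopies, so Theorem \ref{th:toric} applies to them. We denote their $A_\infty$-operations by $\fm_d^\bT$.

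\subsection{Holomorphic polygons in $Y$}

\begin{proposition}\label{pr:thimble}
After a change of the K\"ahler potential on a compact set, the balls $D_s$ are Lagrangian in $Y$. Let $L_s'$ be the extension of $D_s$ by parallel transport along the ray of argument $-2\pi\varepsilon_s$. Then $L_s'$ is isotopic to $L_{j_s}$ through admissible Lagrangians.
\end{proposition}

\begin{proof}
Let $\phi(u)$ be a Lipschitz function with positive definite Hessian which is a potential for the flat form over $2\ell P$. Put
\[
 \psi=\phi(u)+C_1\sum_{i<k,\ j<n-k}\nu_{ij}(u).
\]
Recall that $\nu_{ij}(u)=\log|p_{i\times j}/p_{J_0}|$, and that these functions are linear coordinates on $M_\bR$. For large $C_1$, the function $\psi$ tends to $-\infty$ along $Y\setminus\bT$, and is bounded above by an affine function of $\log\Psi$. For large $C_2$, the regularized maximum of $\psi$ and $\Psi-C_2$ is a K\"ahler potential on $Y$. It equals $\psi$ over $2\ell P$, and $\Psi-C_2$ outside a compact set.

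For $\tau$ between $0$ and $\tau_s$, extend the ball given by Lemma \ref{lm:straight} by parallel transport. Use a path of increasing modulus which turns through the angle $-2\pi(\tau_s-\tau)$ and then follows the ray of argument $-2\pi\varepsilon_s$. This is possible by Proposition \ref{pr:tame}. For $\tau=\tau_s$ we obtain $L_s'$. For $\tau=0$ the ball lies in $\zeta^{j_s}Y_{>0}$, and we obtain the thimble $L_{j_s}$ with its end turned through the angle $-2\pi\varepsilon_s$.
\end{proof}

The intersection points of the $L_s'$ are the points $e_x$. We use the standard complex structure on $Y$ and on $\bT$. All perturbations needed for transversality are taken to be supported over $(1-\eta)\ell P$, which contains every $e_x$, and to be the same in $Y$ and in $\bT$.

\begin{proposition}\label{pr:polygon}
The $A_\infty$-operations among $L_0',\dots,L_m'$ in $Y$ satisfy
\[
 \fm_d(e_{x_d},\dots,e_{x_1})=\fm_d^\bT(e_{x_d},\dots,e_{x_1})+\sum_{x\succ x_1+\dots+x_d}c_x\,e_x
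\]
for some $c_x\in\bC$. The first term on the right is a multiple of $e_{x_1+\dots+x_d}$, and is zero if there is no such generator.
\end{proposition}

\begin{proof}
Let $\gamma$ be a holomorphic polygon in $Y$ with boundary on the $L'_s$. Outside the disk of radius $e^\ell$, the map $W\circ\gamma$ is holomorphic and has boundary values on rays. By the open mapping theorem, $|W\circ\gamma|\le e^\ell$. Hence $\partial\gamma$ lies on the balls $D_s$.

Suppose that $\gamma$ has inputs $e_{x_1},\dots,e_{x_d}$ and output $e_x$. The lifts of $\Gamma_s$ to the universal cover of $\bT$ are
\[
 \theta=2\pi\bigl(j_sw/n-\tau_sf(u/\ell)-z\bigr),\qquad z\in M,
\]
and the label $z$ increases by $x_t$ as $\partial\gamma$ passes through $e_{x_t}$. Thus
\[
 [\partial\gamma]=x-x_1-\dots-x_d\in H_1(\bT;\bZ).
\]
The function $p_{i\times j}/p_{J_0}$ is regular on $Y$, so $\nu_{ij}([\partial\gamma])$ is the number of its zeros on $\gamma$. This number is non-negative, and is zero if $i=k$ or $j=n-k$. Consequently, either $x\succ x_1+\dots+x_d$, or $x=x_1+\dots+x_d$ and $\gamma$ lies in $\bT$.

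It remains to show that every polygon $\gamma$ in $\bT$ with boundary on the $\Gamma_s'$ has its boundary on the balls $D_s$. The function $\delta(u/\ell)$ is plurisubharmonic outside $\ell B$. Outside $\ell B'$, the form $d^c\delta$ vanishes on each $\Gamma_s'$, because $df$ takes values tangent to $\partial B$ and $\nabla\delta$ is the corresponding normal. By the maximum principle and the Hopf lemma, $\gamma$ lies over $\ell B'$.

Take a point $t$ of the annulus $e^\ell<|t|<e^{\ell+1}$ whose argument is none of the $-2\pi\varepsilon_s$. By Lemma \ref{lm:straight}, the hypersurface $W^{-1}(t)$ misses all the $\Gamma_s'$ over $\ell B'$. Since the $\Gamma_s'$ lift to graphs, $\gamma$ can be deformed over $\ell B'$, keeping its vertices and boundary conditions, to a polygon over the convex hull of the $u$-coordinates of its vertices. On that polygon $|W|\le e^{\rho_0}<e^\ell$. The intersection number of $\gamma$ with $W^{-1}(t)$ is therefore zero, and $\gamma$ misses $W^{-1}(t)$ by positivity of intersections. By the open mapping theorem, $W\circ\gamma$ omits the whole open annulus. Hence $|W\circ\gamma|\le e^\ell$, as required.
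\end{proof}

\subsection{The Pl\"ucker relations}

Put $R_{ij}=\Hom^*(L_i,L_j)$ for $i\le j$. We apply the preceding results with $j_0,\dots,j_m$ a sequence of consecutive integers. For $i$ and $j$ in this interval, $R_{ij}$ has a basis of elements $e_x$ of degree zero, indexed by $x\in(j-i)\Delta\cap M$. This proves part 1 of Theorem \ref{th:main2}. By Theorem \ref{th:toric} and Proposition \ref{pr:polygon}, the bases can be rescaled so that
\begin{equation}\label{eq:lead}
 e_{x'}\,e_x=e_{x+x'}+\sum_{x''\succ x+x'}c_{x''}\,e_{x''}.
\end{equation}
Refine $\prec$ to a translation-invariant total order and consider lowest terms. It follows that products of non-zero composable elements are non-zero, and that $\bigoplus R_{ij}$ is generated by the elements
\[
 e_I^{(i)}=e_{x_I}\in R_{i,i+1}.
\]

The Floer cohomology of a pair of contractible Lagrangians is graded by $H_1(Y;\bZ)$, up to an overall translation. We record this grading by the winding numbers of the functions $p_{J_r}/p_{J_{r-1}}$. Then $e_x$ is homogeneous of degree $\wt(x)$. The $x_I$ have distinct weights $\mathbf 1_I-\mathbf 1_{I_0}$, so the lines $\bC e_I^{(i)}$ are independent of all choices. The automorphism $\sigma$ preserves $\omega$, $W$, and each $L_j$, and permutes the functions $p_{J_r}/p_{J_{r-1}}$ cyclically. Hence $\sigma$ or its inverse acts on $\bigoplus R_{ij}$ by an algebra automorphism with
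\begin{equation}\label{eq:cyclic}
 \bC e_I^{(i)}\longmapsto\bC e_{I+1}^{(i)} .
\end{equation}

Equation \eqref{eq:lead} and Lemma \ref{lm:lattice}(3) give
\begin{equation}\label{eq:normal}
 e_I^{(i+1)}e_{I_0}^{(i)}=e_{I_0}^{(i+1)}e_I^{(i)}.
\end{equation}
Fix $e_I^{(0)}$ and $e_I^{(1)}$ using the interval $[0,2]$, and scale the remaining generators so that \eqref{eq:normal} holds for all $i\in\bZ$. Given a relation among the generators, multiply it by $e_{I_0}$ on one side, move this factor to the other side by \eqref{eq:normal}, and cancel it. This shows that the relations are invariant under $i\mapsto i\pm1$. Therefore $R_{ij}=R_{j-i}$ for a graded domain $R$ generated by elements $e_I$ of degree one.

\begin{lemma}\label{lm:three}
For $|S|=k-2$ and $a<b<c<d$, there is a constant $\kappa\ne0$ such that
\begin{equation}\label{eq:three}
 e_{Sac}\,e_{Sbd}-e_{Sad}\,e_{Sbc}=\kappa\,e_{Sab}\,e_{Scd}.
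\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:lead} and Lemma \ref{lm:lattice}(2), the products $e_{Sab}e_{Scd}$ and $e_{Sac}e_{Sbd}$ have distinct lowest terms. They are thus linearly independent, in whichever order the factors are taken. By \eqref{eq:cyclic}, this statement remains valid for any cyclic rotation of the order on $\{1,\dots,n\}$. For the rotation in which $b<c<d<a$, it says that $e_{Sad}e_{Sbc}$ and $e_{Sac}e_{Sbd}$ are linearly independent.

The left-hand side of \eqref{eq:three} is therefore non-zero, and its two products have the same lowest term. By Lemma \ref{lm:lattice}(2), it is a non-zero multiple of $e_x$ for $x=x_{Sab}+x_{Scd}$, and $x\succ x_{Sac}+x_{Sbd}$. No lattice point of $2\Delta$ is then $\succ x$, so that $e_x=e_{Sab}e_{Scd}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
We must identify $R$ with the homogeneous coordinate ring of $X$. Call $|I\setminus J|$ the distance between $I$ and $J$.

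We first prove $e_Ie_J=e_Je_I$ by induction on the distance. For distance one, it follows from \eqref{eq:lead} and Lemma \ref{lm:lattice}(1). Otherwise, let $a,b,c,d$ consist of two elements of $I\setminus J$ and two elements of $J\setminus I$, and put $S=J\setminus\{a,b,c,d\}$. One of the six indices in \eqref{eq:three} is $J$, and the other five are closer to $I$. Since $e_I$ commutes with these five generators, $\kappa\neq0$, and $R$ is a domain, $e_I$ commutes with $e_J$.

Put $z_I=e_I/e_{I_0}$ in the fraction field of $R$. If $I$ has distance at least two from $I_0$, choose $a<b$ in $I\setminus I_0$ and $c<d$ in $I_0\setminus I$, and write $I=Sab$. Then $b<c$, and
\begin{equation}\label{eq:rec}
 \kappa\,z_I\,z_{Scd}=z_{Sac}\,z_{Sbd}-z_{Sad}\,z_{Sbc},
\end{equation}
where all the indices other than $I$ are closer to $I_0$. Hence every $z_I$ is a rational function of the $N$ elements $z_J$ with $J$ at distance one from $I_0$. These $N$ elements are algebraically independent, because $\dim R_d$ grows like $d^N$. Regard them as the affine Pl\"ucker coordinates on the open Schubert cell of $X$ determined by $I_0$. Let $Z_I$ be the $I$-th Pl\"ucker coordinate on this cell, normalized by $Z_{I_0}=1$. Up to sign it is a minor of a generic matrix, so the $Z_I$ for $I\ne I_0$ are pairwise non-proportional irreducible polynomials. They satisfy \eqref{eq:rec} with $\kappa=1$.

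We claim that $z_I\in\bC^*Z_I$, and argue by induction on the distance from $I_0$. For distance two, this is immediate from \eqref{eq:rec}. For distance at least three, \eqref{eq:rec} gives
\[
 z_I\,Z_{Scd}=c_1Z_{Sac}Z_{Sbd}-c_2Z_{Sad}Z_{Sbc},\qquad c_1,c_2\in\bC^*.
\]
Thus $z_I$ can have poles only along $Z_{Scd}=0$. Another choice of $a,b,c,d$ gives a different irreducible divisor, so $z_I$ is a polynomial. Then $Z_{Scd}$ divides $(c_1-c_2)Z_{Sad}Z_{Sbc}$. This forces $c_1=c_2$ and $z_I=c_1Z_I$.

It follows that $R$ is the algebra generated by the elements $e_{I_0}Z_I$, which is $\bigoplus_{d\ge0}H^0(X,\cO(d))$.
\end{proof}

\subsection{The derived equivalence}

In a minimal model of $\Fuk W$, the objects $L_j$ and the morphisms from $L_i$ to $L_j$ for $i\le j$ form an $A_\infty$-subcategory. It is concentrated in degree zero, and so has no higher products. This gives an exact functor
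\[
 \mathcal G\colon\perf^{\bZ}R\longrightarrow D^b\Fuk W,\qquad R(j)\longmapsto L_j,
\]
on perfect complexes of graded $R$-modules. Let
\[
 K=\Bigl(R\to E\otimes R(1)\to{\textstyle\bigwedge^2}E\otimes R(2)\to\cdots\Bigr),\qquad E=R_1^*,
\]
be the Koszul complex of the generators $e_I$.

\begin{lemma}\label{lm:Koszul}
One has $\mathcal G(K(j))=0$ for all $j\in\bZ$.
\end{lemma}

\begin{proof}
Since $\mathcal G(K(j))$ is built from the $L_i$, it suffices to show that $\Hom^*(L_i,\mathcal G(K(j)))=0$ for every $i$. We compute this group with the sequence
\[
 (j_0,j_1,\dots,j_m)=\bigl(i,\ j,\ j+1,\ \dots,\ j+\tbinom nk\bigr).
\]
The complex has a finite basis indexed by pairs $(\mathcal I,e_x)$, where $\mathcal I$ is a set of Pl\"ucker indices and $e_x$ is a generator of the morphisms from $L_i$ to $L_{j+|\mathcal I|}$. Label such a pair by $x-\sum_{I\in\mathcal I}x_I\in M$. By Proposition \ref{pr:polygon}, the differential is the sum of a part defined by the $\fm_d^\bT$, which preserves the label, and a part which increases it for $\prec$.

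Our generators $e_I^{(t)}$ differ from those normalized by Theorem \ref{th:toric} for this sequence by non-zero factors of the form $a_tb_I$, since both satisfy \eqref{eq:normal}. Hence the associated graded complex computes the morphisms on $X_0$ from $\cO(i)$ to a twist of the Koszul complex of a basis of $H^0(X_0,\cO(1))$. The latter complex is exact, since these sections have no common zero. The associated graded complex is therefore acyclic, and so is the original one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main1}]
The category $D^b\coh X$ is the idempotent completion of the quotient of $\perf^\bZ R$ by the thick subcategory generated by the $K(j)$ \cite{Nee}. The category $D^b\Fuk W$ has a full exceptional collection, and hence is idempotent complete. By Lemma \ref{lm:Koszul}, the functor $\mathcal G$ induces
\[
 \overline{\mathcal G}\colon D^b\coh X\longrightarrow D^b\Fuk W,\qquad\cO(j)\longmapsto L_j .
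\]
For $i\le j$, the line bundle $\cO(j-i)$ has no higher cohomology, so $\overline{\mathcal G}$ is bijective on $\Hom^*(\cO(i),\cO(j))$ by Theorem \ref{th:main2}. For fixed $j$, the $\cO(i)$ with $i\le j$ split-generate $D^b\coh X$. Hence $\overline{\mathcal G}$ is bijective on $\Hom^*(\mathcal E,\cO(j))$ for all $\mathcal E$ and $j$, and so it is fully faithful.

Its image $\cC$ is admissible, since $X$ is smooth and projective \cite{BK}. By \eqref{eq:Serre} one has $\mathbb S\cC=\cC$. The left and right orthogonals of $\cC$ thus coincide, and
\[
 D^b\Fuk W=\cC\oplus\cC^\perp .
\]
Each member of a distinguished basis of thimbles is indecomposable, so it lies in $\cC$ or in $\cC^\perp$. The classes of those in $\cC$ generate $K_0(\cC)=K_0(X)$, which has rank $\binom nk$. By Proposition \ref{pr:tame}, the basis has at most $\binom nk$ members. All of them therefore lie in $\cC$, and $\cC^\perp=0$.
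\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:24}]
The critical values are $\ii^{\,j}W_+$ for $j=0,\dots,3$, and $0$. The two critical points over $0$ are those outside $\bT$. Let $V_\pm$ be their thimbles along a path through the fourth quadrant. Then $(V_+,V_-,L_0,L_1,L_2,L_3)$ is a distinguished basis. By Theorem \ref{th:main1}, the $V_\pm$ correspond to exceptional objects which generate $\langle\cO,\dots,\cO(3)\rangle^\perp$. On the quadric $\Gr(2,4)$, this category is the orthogonal sum of the two categories generated by the spinor bundles \cite{Kap}, which are the bundles in the statement. Its only indecomposable objects are their shifts.
\end{proof}

\begin{remark}
The cyclic symmetry enters through Lemmas \ref{lm:vector} and \ref{lm:three}. Other flag manifolds do not have this symmetry, and our proof does not cover them.
\end{remark}

\begin{thebibliography}{BCKS98}
\small

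\bibitem[Abo06]{Abo06} M.~Abouzaid, \emph{Homogeneous coordinate rings and mirror symmetry for toric varieties}, Geom. Topol. 10 (2006).

\bibitem[Abo09]{Abo09} M.~Abouzaid, \emph{Morse homology, tropical geometry, and homological mirror symmetry for toric varieties}, Selecta Math. 15 (2009).

\bibitem[AKO06]{AKO} D.~Auroux, L.~Katzarkov, and D.~Orlov, \emph{Mirror symmetry for del Pezzo surfaces: vanishing cycles and coherent sheaves}, Invent. Math. 166 (2006).

\bibitem[BCKS98]{BCKS} V.~Batyrev, I.~Ciocan-Fontanine, B.~Kim, and D.~van Straten, \emph{Conifold transitions and mirror symmetry for Calabi-Yau complete intersections in Grassmannians}, Nuclear Phys. B 514 (1998).

\bibitem[BK89]{BK} A.~Bondal and M.~Kapranov, \emph{Representable functors, Serre functors, and mutations}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).

\bibitem[Cas20]{Cas} M.~Castronovo, \emph{Fukaya category of Grassmannians: rectangles}, Adv. Math. 372 (2020).

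\bibitem[EHX97]{EHX} T.~Eguchi, K.~Hori, and C.-S.~Xiong, \emph{Gravitational quantum cohomology}, Internat. J. Modern Phys. A 12 (1997).

\bibitem[FLTZ12]{FLTZ} B.~Fang, C.-C.~M.~Liu, D.~Treumann, and E.~Zaslow, \emph{T-duality and homological mirror symmetry for toric varieties}, Adv. Math. 229 (2012).

\bibitem[GGI16]{GGI} S.~Galkin, V.~Golyshev, and H.~Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).

\bibitem[GL96]{GL} N.~Gonciulea and V.~Lakshmibai, \emph{Degenerations of flag and Schubert varieties to toric varieties}, Transform. Groups 1 (1996).

\bibitem[GPS24]{GPS} S.~Ganatra, J.~Pardon, and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem[Han19]{Han} A.~Hanlon, \emph{Monodromy of monomially admissible Fukaya-Seidel categories mirror to toric varieties}, Adv. Math. 350 (2019).

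\bibitem[HK22]{HK} P.~Hacking and A.~Keating, \emph{Homological mirror symmetry for log Calabi-Yau surfaces}, Geom. Topol. 26 (2022).

\bibitem[Kap88]{Kap} M.~Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. 92 (1988).

\bibitem[Kar19]{Kar} S.~Karp, \emph{Moment curves and cyclic symmetry for positive Grassmannians}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem[MR20]{MR} B.~R.~Marsh and K.~Rietsch, \emph{The B-model connection and mirror symmetry for Grassmannians}, Adv. Math. 366 (2020).

\bibitem[Nee92]{Nee} A.~Neeman, \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[NNU10]{NNU} T.~Nishinou, Y.~Nohara, and K.~Ueda, \emph{Toric degenerations of Gelfand-Cetlin systems and potential functions}, Adv. Math. 224 (2010).

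\bibitem[NU14]{NU} Y.~Nohara and K.~Ueda, \emph{Floer cohomologies of non-torus fibers of the Gelfand-Cetlin system}, arXiv:1409.4049.

\bibitem[Pas14]{Pas} J.~Pascaleff, \emph{Floer cohomology in the mirror of the projective plane and a binodal cubic curve}, Duke Math. J. 163 (2014).

\bibitem[Pom21]{Pom} D.~Pomerleano, \emph{Intrinsic mirror symmetry and categorical crepant resolutions}, arXiv:2103.01200.

\bibitem[PS15]{PS} T.~Perutz and N.~Sheridan, \emph{Automatic split-generation for the Fukaya category}, arXiv:1510.03848.

\bibitem[Rie08]{Rie} K.~Rietsch, \emph{A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$}, Adv. Math. 217 (2008).

\bibitem[RW19]{RW} K.~Rietsch and L.~Williams, \emph{Newton-Okounkov bodies, cluster duality, and mirror symmetry for Grassmannians}, Duke Math. J. 168 (2019).

\bibitem[Sei01]{Sei01} P.~Seidel, \emph{More about vanishing cycles and mutation}, Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001.

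\bibitem[Sei02]{Sei02} P.~Seidel, \emph{Fukaya categories and deformations}, Proceedings of the ICM (Beijing, 2002), Vol.~II.

\bibitem[Sei08]{Sei08} P.~Seidel, \emph{Fukaya categories and Picard-Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Sei12]{Sei12} P.~Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. I}, J. Symplectic Geom. 10 (2012).

\bibitem[Sik94]{Sik} J.-C.~Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994.

\bibitem[Ued05]{Ued} K.~Ueda, \emph{Stokes matrices for the quantum cohomologies of Grassmannians}, Int. Math. Res. Not. (2005).

\end{thebibliography}

\end{document}
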